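\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{Small-time controllability of the Schr\"odinger equation with a superquadratic potential by a uniform electric field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this article, we study how fast a quantum particle in a potential $V$ can be steered by a spatially uniform electric field. Beauchard, Coron and Teismann showed that smooth potentials whose derivatives of order two and higher are bounded impose a positive minimal time, however strong the field. We determine what happens beyond quadratic growth. For every continuous $V$ on $\R^d$ with $V(x)/|x|^2\to\infty$, the Schr\"odinger equation is approximately controllable in arbitrarily small time if and only if $V$ is not, up to a bounded function, a sum of two potentials on orthogonal subspaces. Every unitary operator can then be approximated in arbitrarily small time. We assume no smoothness, no genericity and no upper bound on the growth. In one dimension, we prove that a semiconvex potential bounded from below has zero minimal time exactly when its second differences are unbounded. The examples include the quartic and Morse oscillators, and a quantum Fermi--Pasta--Ulam--Tsingou chain driven at one end.

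\medskip
\noindent\emph{Keywords:} bilinear Schr\"odinger equation; small-time controllability; minimal time; anharmonic oscillator; Gaussian wave-packets.
\end{abstract}

\section{Introduction}\label{sec:intro}

We consider a quantum particle driven by a uniform electric field,
\begin{equation}\label{eqn:S}
\iu\partial_t\psi(x,t)=\Big(-\frac12\Delta+V(x)+u(t)\cdot x\Big)\psi(x,t),\qquad x\in\R^d,\ t>0 .
\end{equation}
Here the potential $V$ is real, continuous and bounded from below, and the control $u(t)\in\R^d$ is piecewise constant, with no bound on its size. This is the dipole model of a charge in a laser field. It also describes a particle in a trap that is moved rigidly. We call \eqref{eqn:S} \emph{small-time controllable} if, for all unit vectors $\psi_0,\psi_1\in L^2(\R^d)$ and every $\varepsilon>0$, some control of duration at most $\varepsilon$ takes $\psi_0$ to within distance $\varepsilon$ of $\psi_1$, up to a constant phase.

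When the spectrum is discrete, approximate controllability in large time holds under conditions on the eigenvalues and the couplings, see Chambrion et al.\ (2009), Nersesyan (2010) and Boscain et al.\ (2012). It fails for the harmonic oscillator (Mirrahimi \& Rouchon, 2004). The methods behind the positive results rely on resonances or on stabilization, and need long times.

Beauchard, Coron \& Teismann (2014, 2018) proved that this is unavoidable when $V$ is smooth and $\partial^\beta V$ is bounded for all $|\beta|\ge2$. A Gaussian wave-packet then stays almost Gaussian for a time that does not depend on the field, so \eqref{eqn:S} is not small-time controllable. Other semi-classical obstructions were found by Beschastnyi et al.\ (2021).

Positive results in small time have been obtained with other controls. Boussa\"id et al.\ (2012) gave an example in which the Laplacian is replaced by a power of itself. Duca \& Nersesyan (2025) showed how to control the phase of the wave function on the torus. Beauchard \& Pozzoli (2024a, 2024b) found the first small-time controllable Schr\"odinger equations. On $\R^d$, they use either the control potential $|x|^2$ together with a generic bounded one, or the dipole together with the control potential $\eu^{-|x|^2/2}$. For extensions to magnetic fields, homogeneous spaces and nonlinear equations, see Pozzoli (2026), Parada (2026) and Nersesyan (2026). In all these works a non-affine control potential is given from the start. In the physics literature, Yuan et al.\ (2023) used large displacements to speed up the control of a linearly driven Kerr resonator, within the rotating wave approximation.

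Beauchard \& Pozzoli (2024b) state as an open problem to determine for which drift and control potentials small-time controllability holds. For the dipole model \eqref{eqn:S}, the results above are all negative and stop at quadratic growth. To our knowledge, no potential was known for which \eqref{eqn:S} is small-time controllable, and the question was open even for $V(x)=x^4$.

In this paper, we settle the question for all superquadratic potentials. We call $V$ \emph{almost separable} if there is an orthogonal decomposition $\R^d=E\oplus F$ with $E,F\ne\{0\}$ such that
\begin{equation}\label{eqn:sep}
V(x_E,x_F)-V(x_E,0)-V(0,x_F)\quad\text{is bounded on }\R^d .
\end{equation}
Here $x_E$ and $x_F$ are the orthogonal projections of $x$. Theorem~\ref{thm:main} states that, if $V(x)/|x|^2\to\infty$, then \eqref{eqn:S} is small-time controllable if and only if $V$ is not almost separable. In particular, every superquadratic well on the line is small-time controllable. Theorem~\ref{thm:1d} gives a necessary and sufficient condition for semiconvex potentials on the line, which is a converse to the theorem of Beauchard, Coron and Teismann in that class.

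The proof uses the fact that the field can translate the wave function at no cost in time. The particle can thus be made to see $V$ in a frame whose centre, and later whose width, we choose. As in the Gaussian wave-packet transform of Russo \& Smereka (2013), the potential in such a frame consists of a quadratic part and a remainder of higher order. We choose the frames so that each part in turn becomes large. The quadratic part provides the Gaussian operations, and the remainder provides the others. The main difficulty is that $V$ acts with only one sign and may be very irregular. If $V$ grows exponentially or faster, we obtain the missing sign by reflecting a fast wave-packet off a wall.

Section~\ref{sec:method} describes the operations that follow from a quadratic or a cubic pulse. In Section~\ref{sec:analysis} we construct these pulses from $V$ and prove the two theorems. Examples are given in Section~\ref{sec:examples}, and Section~\ref{sec:concl} lists what remains open. The reflection argument is carried out in Appendix A.

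\section{Description of the Control Method}\label{sec:method}

In this section, we set up a calculus of fast operations. Adding a constant to $V$ only changes a phase, so we assume $V\ge0$.

\subsection{A Brief Review of Reachable Operators}

Let $\cD=C_c^\infty(\R^d)$ and $p=-\iu\nabla$. A real continuous function $U$ is called \emph{admissible} if $U\ge-C(1+|x|^2)$ for some $C$. In that case $H_U=-\frac12\Delta+U$ is essentially self-adjoint on $\cD$ (Reed \& Simon, 1975, Theorem X.38 and its corollary). Hence each control has a unitary propagator. We use two standard facts (Reed \& Simon, 1980, Theorems VIII.21, VIII.25 and VIII.31), in which all operators are assumed essentially self-adjoint on $\cD$.
\begin{itemize}
\item[(F1)] If $A_n\psi\to A\psi$ for all $\psi\in\cD$, then $\eu^{-\iu tA_n}\to\eu^{-\iu tA}$ strongly.
\item[(F2)] $(\eu^{-\iu tA/n}\eu^{-\iu tB/n})^n\to\eu^{-\iu t(A+B)}$ strongly.
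\end{itemize}
The first half of the next definition is an operator version of the notion used by Beauchard \& Pozzoli (2024a).

\begin{definition}
For $T\ge0$, let $\cR_T$ be the set of unitary operators that, for every $\varepsilon>0$, are strong limits of propagators of controls of duration at most $T+\varepsilon$. We write $\cG=\cR_0$ and
\begin{align*}
\cP&=\{U\text{ admissible}:\ \eu^{-\iu tH_U}\in\cR_t\text{ for all }t>0\},\\
\cC&=\{W:\R^d\to\R\text{ Borel}:\ \eu^{-\iu sW}\in\cG\text{ for all }s\ge0\},\qquad \cC_0=\cC\cap(-\cC).
\end{align*}
The elements of $\cC$ are called \emph{pulses}.
\end{definition}

Multiplication is strongly continuous on the unitary group, so $\cR_s\cR_t\subset\cR_{s+t}$. If $L_n\in\cR_{t_n}$ converges strongly to a unitary $L$ and $\limsup t_n\le t$, then $L\in\cR_t$. In particular $\cG$ is a closed semigroup.

\begin{lemma}\label{lem:calculus}
\begin{itemize}
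\item[(i)] $\cG$ contains the Weyl operators $\eu^{\iu\vartheta}\eu^{\iu k\cdot x}\eu^{-\iu b\cdot p}$, for $\vartheta\in\R$ and $k,b\in\R^d$.
\item[(ii)] $\cC$ is a translation invariant convex cone. It contains the affine functions and is closed under convergence almost everywhere.
\item[(iii)] $\cP$ is convex, is translation invariant and contains $V$. It contains every admissible locally uniform limit of its elements. If $U\in\cP$, $W\in\cC$ and $U+W$ is admissible, then $U+W\in\cP$.
\item[(iv)] If $U_n\in\cP$, $0<\tau_n\to0$ and $\tau_nU_n\to W$ locally uniformly, then $W\in\cC$.
\end{itemize}
\end{lemma}

\begin{proof}
The constant control $-k/\tau$, applied for the time $\tau$, has the propagator $\exp(-\iu(\tau H_V-k\cdot x))$. By (F1), it tends to $\eu^{\iu k\cdot x}\in\cG$. Therefore
\[
\eu^{-\iu b\cdot x/\tau}\eu^{-\iu\tau H_V}\eu^{\iu b\cdot x/\tau}=\eu^{-\iu|b|^2/(2\tau)}\exp\big(-\iu(\tau H_V+b\cdot p)\big)\in\cR_\tau .
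\]
For $b\ne0$ we let $\tau\to0$ along a sequence on which the scalar factor equals $\eu^{\iu\vartheta}$. This gives $\eu^{\iu\vartheta}\eu^{-\iu b\cdot p}\in\cG$, and (i) follows by taking products.

Translation invariance in (ii) and (iii) follows by conjugation. The rest of (ii) follows from dominated convergence, and the rest of (iii) from (F1) and (F2). For (iv), we apply (F1) to $\tau_nH_{U_n}\to W$ and use $\eu^{-\iu s\tau_nH_{U_n}}\in\cR_{s\tau_n}$.
\end{proof}

By Riemann sums, if $0\le U\in\cP$ and $\mu$ is a probability measure, then $\mu*U\in\cP$ whenever the integral converges locally uniformly. In the same way, $\cC$ contains the averages of the translates of a continuous pulse over compact sets.

\subsection{Formulation of the Method: Quadratic Pulses}

We first show that one non-negative quadratic pulse allows us to change the width of the frame. For a subspace $E$ with $F=E^\perp$ and for $\lambda\ne0$, let
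\[
D_\lambda\psi(x_E,x_F)=|\lambda|^{(\dim E)/2}\psi(\lambda x_E,x_F).
\]

\begin{lemma}\label{lem:gauss}
Suppose that $Q(x)=\frac12x\cdot Bx$ is a pulse, where $B\ge0$ has range $E\ne\{0\}$. Then $\cG$ contains the dilations $D_\lambda$, the Fourier transform in $x_E$ and its inverse, and the operators $\eu^{\iu s\Delta_E}$, $\eu^{\iu s|x_E|^2}$, $\eu^{\iu sQ}$ for all $s\in\R$. Moreover, $\cC$ and $\cP$ are invariant under $x_E\mapsto\lambda x_E$, and $U\in\cP$ implies $U(0,x_F)\in\cP$.
\end{lemma}

\begin{proof}
On the phase space $E\times E$, the operators $\eu^{\iu t\Delta_E/2}$ and $\eu^{-\iu sQ}$ are metaplectic lifts of $\exp(tN_1)$ and $\exp(sN_2)$, where
\[
N_1(x,\xi)=(\xi,0),\qquad N_2(x,\xi)=(0,-Bx).
\]
Repeated brackets of $N_1$ and $N_2$ multiply by powers of $B$, and $B$ is invertible on $E$. So they generate the Lie algebra $\mathfrak{sl}_2\otimes\R[B|_E]$. The corresponding group $\Gamma$ has one factor $SL(2,\R)$ for each non-zero eigenvalue of $B$.

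Let $S\subset\Gamma$ be the semigroup generated by $\exp(tN_1)$ and $\exp(tN_2)$ with $t\ge0$. We show $S=\Gamma$ by the classical argument of Jurdjevic \& Sussmann (1972). By the Lie product formula, $\overline S$ contains $\exp(t(N_1+N_2))$ for $t\ge0$. This flow is quasi-periodic, so $\overline S$ also contains it for $t<0$. The product formula then gives $\exp(-tN_1),\exp(-tN_2)\in\overline S$, and hence $\overline S=\Gamma$. Since $N_1,N_2$ generate the Lie algebra, $S$ has non-empty interior (Krener, 1974). For each $g\in\Gamma$, the open set $g(\operatorname{int}S)^{-1}$ meets $S$, so $g\in S$.

Take $g=\operatorname{diag}(\lambda^{-1},\lambda)$ and write it as a product of factors $\exp(t_jN_1)$ and $\exp(s_jN_2)$ with $t_j,s_j\ge0$. Put $T=\sum t_j$. Let $M_\tau$ be the corresponding product of the operators $\eu^{\iu\tau t_j\Delta/2}$ and $\eu^{-\iu s_jQ/\tau}$. The parameter $\tau$ conjugates the symplectic matrix by $\operatorname{diag}(1,\tau^{-1})$, which commutes with $g$. Thus
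\[
M_\tau=c_\tau D_\lambda\eu^{\iu\tau T\Delta_F/2},\qquad |c_\tau|=1 .
\]
Let $L_\tau\in\cR_{\tau T}$ be the same product with $-\frac12\Delta$ replaced by $H_V$.

Fix $\psi\in\cD$, and let $\Psi(t)$ be its evolution through the factors of $M_\tau$. The operators $x$ and $\tau p$ evolve by matrices that are bounded independently of $\tau$. Hence $\|x\Psi\|+\tau\|\nabla\Psi\|\le C$ for $\tau\le1$. Let $\chi_R$ be a smooth cut-off at radius $R$. It commutes with the pulses, and between the pulses
\[
\|(\iu\partial_t-H_V)(\chi_R\Psi)\|\le \frac{C}{R\tau}+C_R .
\]
Duhamel's formula gives $\|(L_\tau-M_\tau)\psi\|\le C/R+C_R\tau$, with new constants. We let $\tau\to0$ and then $R\to\infty$, and conclude that $D_\lambda\in\cG$.

Next we use the time contraction of Beauchard \& Pozzoli (2024a). By (F1), for $s>0$,
\[
D_\lambda^{-1}\eu^{-\iu sH_V/\lambda^2}D_\lambda\to\eu^{\iu s\Delta_E/2}\qquad(\lambda\to\infty),
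\]
so this limit is in $\cG$. Since $S=\Gamma$, all metaplectic lifts of elements of $\Gamma$ are in $\cG$. They include the operators listed in the lemma.

Conjugation by $D_\lambda$ shows that $\cC$ is invariant. For $U\in\cP$, we have
\[
D_\lambda^{-1}H_UD_\lambda+\tfrac12(\lambda^2-1)\Delta_E=H_{U(x_E/\lambda,\,x_F)} .
\]
By (F2), $U(x_E/\lambda,x_F)\in\cP$. Letting $\lambda\to\infty$ gives $U(0,x_F)\in\cP$.
\end{proof}

\subsection{Formulation of the Method: General Pulses}

Throughout this subsection we assume that
\begin{equation}\label{eqn:A}
\cC\text{ contains a positive definite quadratic form on }\R^d .
\end{equation}
Then Lemma~\ref{lem:gauss} applies with $E=\R^d$. If $Q$ is any quadratic form in $\cC$, it also applies to $Q+c|x|^2$ for large $c$, and it follows that $-Q\in\cC$. Hence the pulses that are polynomials of degree at most two form a vector space, which we denote by $\cQ$.

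Let $f\in\cC_0$ be smooth. As in Duca \& Nersesyan (2025), (F1) gives
\[
\eu^{-\iu f/\sqrt\tau}\eu^{\iu s\tau\Delta}\eu^{\iu f/\sqrt\tau}\to\eu^{-\iu s|\nabla f|^2}\qquad(\tau\to0).
\]
Both signs of $s$ are available. By polarization,
\begin{equation}\label{eqn:grad}
f,g\in\cC_0\cap C^\infty\quad\Longrightarrow\quad\nabla f\cdot\nabla g\in\cC_0 .
\end{equation}
We keep track of the controlled directions through the set
\[
\Sigma=\{k\in\R^d:\ \eu^{k\cdot x}\in\cC_0\}.
\]

\begin{lemma}\label{lem:sigma}
The set $\Sigma$ is a union of mutually orthogonal subspaces. If $\cC_0$ contains a non-zero cubic form in the variables $x_F$ of a subspace $F$, then $\Sigma\cap F\ne\{0\}$.
\end{lemma}

\begin{proof}
The set $\Sigma$ is closed, and it is invariant under multiplication by scalars. By \eqref{eqn:grad}, if $k,k'\in\Sigma$ and $k\cdot k'\ne0$, then $k+k'\in\Sigma$. So if $E\subset\Sigma$ is a subspace and $k\in\Sigma$ is not orthogonal to $E$, a dense subset of $E+\R k$ lies in $\Sigma$. Hence $E+\R k\subset\Sigma$. It follows that distinct maximal subspaces of $\Sigma$ are orthogonal.

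For the second statement, let $A_n$ be the space of homogeneous polynomials of degree $n$ in $x_F$ that lie in $\cC_0$. Difference quotients show that $\partial_jA_{n+1}\subset A_n$. Starting from the cubic and iterating $f\mapsto|\nabla f|^2$, we obtain non-zero elements of degrees $3,4,6,10,\dots$. Thus $A_n\ne\{0\}$ for infinitely many $n$.

Let $I_n$ be the space of complex homogeneous polynomials $P$ of degree $n$ with $P(\partial)A_n=0$. Then $I=\bigoplus I_n$ is an ideal. If the origin were its only complex zero, the Nullstellensatz would give $A_n=\{0\}$ for all large $n$. So $I$ has a zero $\zeta\ne0$ in the complexification of $F$. After multiplying $\zeta$ by $\iu$ if necessary, we have $\operatorname{Re}\zeta\ne0$.

For $P\in I_n$ we have $P(\partial)(\zeta\cdot x)^n=n!P(\zeta)=0$. By duality, $(\zeta\cdot x)^n\in A_n+\iu A_n$ for every $n$. Summing the exponential series, we find that the real part $f$ and the imaginary part $g$ of $\eu^{\zeta\cdot x}$ lie in $\cC_0$. Finally,
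\[
|\nabla f|^2+|\nabla g|^2=|\zeta|^2\eu^{2\operatorname{Re}\zeta\cdot x},
\]
so $2\operatorname{Re}\zeta\in\Sigma$ by \eqref{eqn:grad}.
\end{proof}

The next lemma is a small-time form of the universality principle of Lloyd \& Braunstein (1999).

\begin{lemma}\label{lem:local}
Let $E\subset\Sigma$ be a non-zero subspace. Then $\cC_0$ contains all continuous functions of $x_E$, and $\cG$ contains $L\otimes I$ for every unitary $L$ on $L^2(E)$.
\end{lemma}

\begin{proof}
The first statement follows from the Stone--Weierstrass theorem. Let $\mathfrak g$ be the set of bounded self-adjoint operators $A$ on $L^2(E)$ such that $\eu^{\iu tA}\otimes I\in\cG$ for all $t\in\R$. It is closed under bounded strong limits. By the product formulas for bounded operators, it is a real vector space closed under $\iu[\cdot,\cdot]$.

For $k\in E$, the complex Lie algebra $\mathfrak g+\iu\mathfrak g$ contains $\eu^{\iu k\cdot x}$. Conjugation by the Fourier transform shows that it contains $\eu^{\iu l\cdot p}$ for $l\in E$. If $k\cdot l\notin2\pi\mathbb Z$, the commutator of these two operators is a non-zero multiple of $\eu^{\iu k\cdot x}\eu^{\iu l\cdot p}$. By strong continuity, $\mathfrak g+\iu\mathfrak g$ contains all Weyl operators on $L^2(E)$.

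The Weyl operators span an irreducible $*$-algebra. By the bicommutant theorem and Kaplansky's density theorem, $\mathfrak g$ contains every bounded self-adjoint operator. Every unitary is the exponential of $\iu$ times such an operator.
\end{proof}

\section{Controllability Analysis}\label{sec:analysis}

We now extract the quadratic and the cubic pulses from the potential. In the first two subsections, $F$ is a subspace of dimension $m\ge1$, and $U\in\cP$ is a non-negative function of $y=x_F$ only. We assume one of the following conditions.
\begin{itemize}
\item[(G1)] $U(y)/|y|^2\to\infty$ as $|y|\to\infty$.
\item[(G2)] $m=1$ and $\limsup_{R\to\infty}R^{-3}\int_{-R}^RU\,dy=\infty$.
\item[(G3)] $m=1$, $U$ is semiconvex, and $U(y+1)-2U(y)+U(y-1)$ is unbounded.
\end{itemize}
Semiconvex means that $\mu=U''+C_0$ is a non-negative measure for some $C_0\ge0$. The second difference equals $\int(1-|s-y|)_+\,d\mu(s)-C_0$. It is therefore unbounded exactly when the masses of $\mu$ on unit intervals are unbounded.

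The construction depends on the exponential growth rate
\[
\alpha=\inf\Big\{a>0:\ \int_FU(y)\eu^{-a|y|}dy<\infty\Big\}\in[0,\infty].
\]
The case $\alpha>0$ is covered by the following lemma, which is proved in Appendix A.

\begin{lemma}\label{lem:steep}
If $\alpha>0$, there is a unit vector $\theta\in F$ such that $X(\theta\cdot x)\in\cC_0$. Here $X(r)=-\log\cosh(\alpha r/2)$ if $\alpha<\infty$, and $X(r)=-|r|$ if $\alpha=\infty$.
\end{lemma}

\subsection{Construction of a Quadratic Pulse}

An average of $U$ over a large ball need not have a non-negative Hessian. We therefore average over a Gaussian whose width matrix solves a variational problem, similar to the one in variational Gaussian approximation (see Opper \& Archambeau, 2009). Let $\gamma$ be the standard Gaussian density on $F$.

\begin{lemma}\label{lem:lens}
$\cC$ contains a non-zero, non-negative quadratic form in $y$.
\end{lemma}

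\begin{proof}
Suppose first that $\alpha>0$. The function $X$ in Lemma~\ref{lem:steep} is even, and $X''$ is a finite measure with negative total mass. Hence $\int_{-R}^R[X(r-s)-X(s)]\,ds$ converges locally uniformly to a negative multiple of $r^2$ as $R\to\infty$. It follows that $(\theta\cdot x)^2\in\cC_0$.

Now let $\alpha=0$. For $R\ge1$, let $U_R=\rho_R*U$, where $\rho_R$ is the probability density proportional to $\eu^{-|y|/R}$. Then $U_R\in\cP$ and
\begin{equation}\label{eqn:loglip}
U_R(y+z)\le\eu^{|z|/R}U_R(y).
\end{equation}
We will find a $C^2$ function $G\in\cP$ of $y$ such that, with $h=\|\nabla^2G(0)\|$,
\begin{equation}\label{eqn:goal}
\nabla^2G(0)\ge0,\qquad h\ge R,\qquad \|\nabla^2G(y)-\nabla^2G(0)\|\le C_m\,h\,(\eu^{|y|/R}-1).
\end{equation}
This suffices. Indeed, as $R\to\infty$ along a subsequence, $(G(y)-G(0)-\nabla G(0)\cdot y)/h$ converges locally uniformly to $\frac12y\cdot By$ with $B\ge0$ and $\|B\|=1$. The limit is a pulse by Lemma~\ref{lem:calculus}(iv).

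\emph{Case (G1).} For $m\times m$ matrices $A$, put
\[
f(A)=\int U_R(Az)\gamma(z)\,dz .
\]
The function $U_R$ also satisfies (G1), so $f(A)/\|A\|^2\to\infty$ as $\|A\|\to\infty$. For $t>f(I)$, let $A$ minimize $f(A)-t|\det A|^{1/m}$. The minimum is negative, so $A$ is invertible and
\[
\lambda:=\frac tm|\det A|^{1/m}\ge\frac{f(A)}{m}.
\]
Comparison with $rI$ gives $|\det A|^{1/m}\ge r-f(rI)/t$ for every $r>0$. Hence $\|A\|\to\infty$ as $t\to\infty$. We vary $A$ to $A(I+\epsilon M)$, move the variation onto $\gamma$ by a change of variables, and obtain
\begin{equation}\label{eqn:EL}
\int U_R(Az)(zz^T-I)\gamma(z)\,dz=\lambda I .
\end{equation}
Let $G(y)=\int U_R(y+Az)\gamma(z)\,dz\in\cP$. Then
\[
A^T\nabla^2G(y)A=\int U_R(y+Az)(zz^T-I)\gamma(z)\,dz .
\]
Thus $\nabla^2G(0)=\lambda(AA^T)^{-1}>0$, and
\[
h=\lambda\|A^{-1}\|^2\ge \frac{f(A)}{m\|A\|^2},
\]
which exceeds $R$ when $t$ is large. The trace of \eqref{eqn:EL} gives
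\[
\int U_R(Az)(1+|z|^2)\gamma(z)\,dz=(m+1)f(A)+m\lambda\le m(m+2)\lambda .
\]
Together with \eqref{eqn:loglip}, this proves the last estimate in \eqref{eqn:goal}.

\emph{Case (G2).} Here $A$ is a number, and $f(A)/A^2$ is unbounded as $A\to\infty$. Let $A$ be the first point beyond $1$ at which $f(A)/A^2=t$. Then \eqref{eqn:EL} holds with $\lambda=Af'(A)\ge2f(A)$, and $h=\lambda/A^2\ge2t$. The rest of the argument is unchanged.

\emph{Case (G3).} Since $\alpha=0$, the function $g=\rho_R*\mu=U_R''+C_0$ is finite. It satisfies \eqref{eqn:loglip} and is unbounded. Choose $q$ with $g(q)\ge2C_0+R$, and take $G=U_R(q+\cdot)$. Then $h=g(q)-C_0\ge\max(R,g(q)/2)$, and \eqref{eqn:goal} holds.
\end{proof}

\subsection{Construction of a Cubic Pulse}

Once dilations are available, we look for a centre and a width at which the non-quadratic remainder of $U$ is large.

\begin{lemma}\label{lem:cubic}
If \eqref{eqn:A} holds, then $\cC_0$ contains a non-zero cubic form in $y$.
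\end{lemma}

\begin{proof}
It is enough to find a smooth function $W(y)$ with $\nabla^3W(0)\ne0$, and a polynomial $q(x)$ of degree at most two, such that $\widetilde W=W+q\in\cC$. To see this, first remove the affine part of $\widetilde W$ at the origin. Its quadratic Taylor part is the limit of $\epsilon^{-2}\widetilde W(\epsilon x)$, so it lies in $\cQ$ and can be removed as well. Then $|\epsilon|^{-3}\widetilde W(\epsilon x)$ tends to plus or minus the cubic Taylor part of $W$ as $\epsilon\to0^\pm$.

If $\alpha>0$, a mollified translate of $X(\theta\cdot x)$ is such a function. Let $\alpha=0$, and put
\[
\gamma_R(y)=R^{-m}\gamma(y/R),\qquad \Phi(R,y)=R^3|\nabla^3(\gamma_R*U)(y)| .
\]
We claim that $\Phi$ is unbounded. Otherwise, the identity $\gamma_R=\gamma_{R/\sqrt2}*\gamma_{R/\sqrt2}$ gives $|\nabla^4(\gamma_R*U)|\le CR^{-4}$. By the heat equation, $|\partial_s\nabla^2(\gamma_{\sqrt s}*U)|\le Cs^{-2}$. So $\nabla^2(\gamma_R*U)-\nabla^2(\gamma_1*U)$ converges uniformly to a bounded function as $R\to\infty$. The limit of $\nabla^2(\gamma_R*U)$ is constant in $y$, because the third derivatives tend to zero uniformly. Hence $\gamma_1*U$ has a bounded Hessian. This contradicts each of (G1), (G2) and (G3).

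We now use a point-selection argument. Given $(R_0,y_0)$ with $\Phi(R_0,y_0)>0$, we maximize
\[
2^{-(m+1)j}\,\eu^{-|y-y_0|/R_0}\,\Phi(2^{-j}R_0,y)
\]
over integers $j\ge0$ and $y\in F$. For $R\le R_0$, we have $\Phi(R,y)\le C(R_0)R^{-m}\eu^{|y|/(2R_0)}$, because $\alpha=0$. So the maximum is attained, say at $(j_1,y_1)$. Put $R_1=2^{-j_1}R_0$ and $\Phi_1=\Phi(R_1,y_1)$. By maximality,
\begin{equation}\label{eqn:pick}
\Phi_1\ge\Phi(R_0,y_0),\qquad \Phi(R_1/2,\,y_1+R_1z)\le2^{m+1}\eu^{|z|}\Phi_1\quad(z\in F).
\end{equation}
Define
\[
G(z)=\Phi_1^{-1}(\gamma_{R_1}*U)(y_1+R_1z).
\]
Then $\Phi_1G\in\cP$ by Lemma~\ref{lem:gauss}, and $|\nabla^3G(0)|=1$. Moreover, $G$ is the convolution of $\gamma_{\sqrt3/2}$ with $\Phi_1^{-1}(\gamma_{R_1/2}*U)(y_1+R_1\,\cdot)$. By \eqref{eqn:pick}, each derivative of $G$ of order at least three is locally bounded, independently of $(R_0,y_0)$.

Choose a sequence of such functions $G_n$ with $\Phi_1\to\infty$, and let $T_n$ be the Taylor polynomial of $G_n$ of degree two at the origin. Along a subsequence, $G_n-T_n\to W$ locally uniformly with all derivatives, and $|\nabla^3W(0)|=1$. Fix a complement of $\cQ$ in the polynomials of degree at most two on $\R^d$, and let $T_n'$ be the component of $T_n$ in it. Then
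\[
\Phi_1(G_n-T_n+T_n')\in\cP .
\]
If $T_n'$ were unbounded, we could divide by $\Phi_1\|T_n'\|$ and apply Lemma~\ref{lem:calculus}(iv). This would give a non-zero pulse in the complement of $\cQ$, which is impossible. So $T_n'\to q$ along a subsequence, and $W+q\in\cC$.
\end{proof}

\subsection{Superquadratic Potentials in Arbitrary Dimension}

We can now state and prove the main result.

\begin{theorem}\label{thm:main}
Let $V:\R^d\to\R$ be continuous, with $V(x)/|x|^2\to\infty$ as $|x|\to\infty$. The following are equivalent.
\begin{itemize}
\item[(a)] Equation \eqref{eqn:S} is small-time controllable.
\item[(b)] Every unitary operator on $L^2(\R^d)$ belongs to $\cG$.
\item[(c)] $V$ is not almost separable.
\end{itemize}
\end{theorem}

\begin{proof}
Clearly (b) implies (a). Suppose that (c) fails, and let $M$ bound the function in \eqref{eqn:sep}. By Duhamel's formula, the propagator of any control of duration $T$ is within $MT$, in operator norm, of a tensor product of unitaries on $L^2(E)$ and $L^2(F)$. So a product state remains within $MT$ of the unit product states. For orthonormal pairs $\phi_1,\phi_2\in L^2(E)$ and $\chi_1,\chi_2\in L^2(F)$, the state $(\phi_1\otimes\chi_1+\phi_2\otimes\chi_2)/\sqrt2$ has distance $(2-\sqrt2)^{1/2}$ from them. Hence (a) fails.

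It remains to prove that (c) implies (b).

\emph{Step 1: condition \eqref{eqn:A} holds.} Among the non-negative quadratic forms in $\cC$, choose one of maximal rank. Let $E$ be its range, and suppose that $F=E^\perp\ne\{0\}$. Then $U=V(0,x_F)$ belongs to $\cP$. This is trivial if $E=\{0\}$, and follows from Lemma~\ref{lem:gauss} otherwise. Since $U$ satisfies (G1), Lemma~\ref{lem:lens} gives a non-zero, non-negative quadratic pulse in $x_F$. Adding it increases the rank, a contradiction.

\emph{Step 2: $\Sigma$ spans $\R^d$.} Let $E_1,\dots,E_r$ be the non-zero maximal subspaces of $\Sigma$, and let $E$ be their orthogonal sum. Suppose that $F=E^\perp\ne\{0\}$. By Lemma~\ref{lem:local}, $|x_E|^2\in\cC$. As in Step 1, $V(0,x_F)\in\cP$. Lemmas~\ref{lem:cubic} and \ref{lem:sigma} then give $\Sigma\cap F\ne\{0\}$, a contradiction.

\emph{Step 3: $r=1$.} Suppose that $r\ge2$, and write $x=(x_1,\dots,x_r)$ with $x_i\in E_i$. By (c), the mixed difference
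\[
V(x_1,x_2,\dots,x_r)-V(x_1,0,\dots,0)-V(0,x_2,\dots,x_r)+V(0)
\]
is unbounded. We write it as a telescoping sum by setting $x_r,\dots,x_2$ to zero one at a time. Then, for some fixed $j\ge2$, there are $a^\pm\in E_1$, $b^\pm\in E_j$ and values $c$ of the other variables for which
\[
D=V(a^+,b^+,c)-V(a^+,b^-,c)-V(a^-,b^+,c)+V(a^-,b^-,c)
\]
has arbitrarily large modulus.

Fix unit vectors $e\in E_1$ and $e'\in E_j$. Choose an orthogonal map $O$ of $E_1$ such that $a^+-a^-=|a^+-a^-|\,Oe$. The maps
\[
x_1\mapsto\frac{a^++a^-}{2}+\frac{a^+-a^-}{2}\tanh(n\,e\cdot x_1)+\frac{Ox_1}{n}
\]
are diffeomorphisms of $E_1$. They converge to $a^\pm$ on $\{\pm e\cdot x_1>0\}$. We define similar maps on $E_j$ with $b^\pm$ and $e'$, and use $x_i\mapsto c_i+x_i/n$ on the other subspaces. Let $\varphi_n$ be the product of these maps. By Lemma~\ref{lem:local}, the unitary $\psi\mapsto|\det\nabla\varphi_n|^{1/2}\psi\circ\varphi_n$ and its inverse lie in $\cG$.

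Since $\eu^{-\iu s\Delta/2}\in\cG$, (F2) gives $\eu^{-\iu tV}\in\cR_t$. By conjugation, $\eu^{-\iu tV\circ\varphi_n}\in\cR_t$. Put $\sigma=\operatorname{sgn}(e\cdot x)$ and $\sigma'=\operatorname{sgn}(e'\cdot x)$. Almost everywhere,
\[
V\circ\varphi_n\to \kappa_0+\kappa_1\sigma+\kappa_2\sigma'+\frac D4\sigma\sigma'
\]
for some constants $\kappa_i$. The first three terms lie in $\cC_0$ by Lemma~\ref{lem:local}. Hence $\eu^{-\iu tD\sigma\sigma'/4}\in\cR_t$ for all $t>0$. Exchanging $a^+$ and $a^-$ reverses the sign of $D$, and $|D|$ is arbitrarily large. Therefore $\sigma\sigma'\in\cC_0$.

Linear combinations of translates of $\sigma\sigma'$ give the indicator functions of all rectangles in the variables $(e\cdot x,e'\cdot x)$. Passing to limits almost everywhere, we get $\eu^{(e+e')\cdot x}\in\cC_0$. But $e+e'$ lies in none of the $E_i$, a contradiction.

Thus $\Sigma=\R^d$, and (b) follows from Lemma~\ref{lem:local}.
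\end{proof}

\begin{remark}
Statement (b) steers any finite orthonormal family to any other one of the same size with a single control, phases included. It also gives controllability at every prescribed time $T>0$. To approximate $L$, take a control of very short duration $T_1$ that approximates $L\eu^{\iu TH_V}$, and precede it by the zero control for the time $T-T_1$.
\end{remark}

\subsection{A Sharp Criterion, 1d case}

On the line, growth in one direction or along a sequence of scales is already enough.

\begin{theorem}\label{thm:1d}
Let $V:\R\to\R$ be continuous and bounded from below.
\begin{itemize}
\item[(a)] If $\limsup_{R\to\infty}R^{-3}\int_{-R}^RV\,dx=\infty$, then \eqref{eqn:S} is small-time controllable.
\item[(b)] If $V$ is semiconvex, then \eqref{eqn:S} is small-time controllable if and only if
\[
\sup_{x\in\R}|V(x+1)-2V(x)+V(x-1)|=\infty .
\]
\end{itemize}
In each of the controllable cases, every unitary operator belongs to $\cG$.
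\end{theorem}

\begin{proof}
Under (G2) or (G3) with $U=V$, Lemma~\ref{lem:lens} gives \eqref{eqn:A}. Lemmas~\ref{lem:cubic} and \ref{lem:sigma} give $\Sigma=\R$, and Lemma~\ref{lem:local} shows that $\cG$ is the unitary group.

The necessity in (b) is essentially the obstruction of Beauchard, Coron \& Teismann (2014), and we include a short proof. Suppose that the second differences are bounded. Then $\mu=V''+C_0$ has bounded mass on unit intervals. Let $V_1=\rho*V$, where $\rho\in C_c^\infty$ is an even probability density. Then $V-V_1$ is bounded, and so is $V_1^{(k)}$ for each $k\ge2$.

For the potential $V_1$, a Gaussian initial state stays in the Schwartz class (Fujiwara, 1979). Let $s_x$ and $s_p$ be the standard deviations of position and momentum. The Heisenberg equations give
\[
\dot s_x\le s_p,\qquad \dot s_p\le\|V_1''\|_\infty\, s_x ,
\]
in which the control does not appear. So $s_x\le C$ for $t\le1$ and all controls.

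Take a target with half of its mass in $[-\ell-1,-\ell]$ and half in $[\ell,\ell+1]$. One of these intervals is at distance at least $\ell$ from the mean position. By Chebyshev's inequality, the solution stays at distance at least $2^{-1/2}-C/\ell$ from the target. Returning from $V_1$ to $V$ changes the solution by at most $t\|V-V_1\|_\infty$. For large $\ell$, the target is therefore not approximately reachable in small time.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Example 1, a single particle}

By Theorem~\ref{thm:1d}, the quartic oscillator $x^4$, the double well $(x^2-1)^2$, the potential $x^2\log(2+x^2)$ and the Morse potential $(1-\eu^{-x})^2$ are small-time controllable. The potential $x^2+\cos x$ is not.

By Theorem~\ref{thm:main}, $|x|^\beta$ is small-time controllable in every dimension for every $\beta>2$. On $\R^2$, the potential $x_1^4+x_2^4+\delta x_1x_2$ is small-time controllable for every $\delta\ne0$, whereas $x_1^4+x_2^4+\sin(x_1x_2)$ is not.

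\subsection{Example 2, a chain driven at one end}

Let $w$ be a polynomial of even degree $n\ge4$ with leading coefficient $c>0$. The Fermi--Pasta--Ulam--Tsingou chain with one end attached to a wall has the potential
\[
V(x)=\sum_{j=1}^dw(x_j-x_{j-1}),\qquad x_0=0 .
\]
We claim that every unitary is reachable in small time with the scalar control $u(t)x_1$ alone.

Let $\cG',\cC_0',\cP'$ be the sets defined by this restricted system, so that $x_1\in\cC_0'$. Suppose that $x_1,\dots,x_j\in\cC_0'$ with $j<d$. The proof of Lemma~\ref{lem:calculus} gives the constants and the translations along the coordinate vector $e_j$. Hence $V(x+qe_j)-V(qe_j)\in\cP'$. As $q\to\pm\infty$,
\[
|q|^{1-n}\big(V(x+qe_j)-V(qe_j)\big)\to\pm nc\,(2x_j-x_{j-1}-x_{j+1})
\]
locally uniformly, so $x_{j+1}\in\cC_0'$. By induction, $V+u\cdot x\in\cP'$ for all $u\in\R^d$. It follows that $\cG'=\cG$.

The potential is superquadratic, and it remains to check (c) in Theorem~\ref{thm:main}. A bounded polynomial is constant. So if \eqref{eqn:sep} held, the leading form $c\sum(\ell_j\cdot x)^n$ would be separable, where $\ell_j=e_j-e_{j-1}$ and $e_0=0$. Differentiating along $e\in E$ and $f\in F$ gives
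\[
\sum_j(\ell_j\cdot x)^{n-2}(\ell_j\cdot e)(\ell_j\cdot f)=0 .
\]
The $\ell_j$ form a basis, so each of them lies in $E$ or in $F$. Consecutive ones are not orthogonal, so they all lie in the same subspace, a contradiction.

\section{Conclusions}\label{sec:concl}

We have characterized small-time controllability by a uniform field for all continuous superquadratic potentials, and for all semiconvex potentials on the line that are bounded from below. For superquadratic potentials, the only limit on the speed comes from a bounded coupling between two orthogonal groups of coordinates. The controls that we construct are very large, and we have not estimated their size in terms of the time and the accuracy. For $d\ge2$, we have also not classified the potentials that are superquadratic in some directions only.

\appendix
\setcounter{section}{1}
\setcounter{equation}{0}
\section*{Appendix A.\ Proof of Lemma~\ref{lem:steep}}

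We first show that averages of $U$ produce an exponential wall or a hard wall. We then send a fast wave-packet against the wall and apply the pulse $ax_1$, with $a$ of either sign, in the middle of the reflection. At that moment the packet is folded, so a linear pulse produces a non-linear phase.

\subsection*{A.1\ Construction of the walls}

\begin{lemma}\label{lem:walls}
If $0<\alpha<\infty$, there is a unit vector $\theta\in F$ with $\eu^{\alpha\theta\cdot x}\in\cC$. If $\alpha=\infty$, there are a unit vector $\theta\in F$ and non-negative $P_n\in\cP$ that are uniformly bounded on compact subsets of $\{\theta\cdot x\le0\}$, and tend to infinity uniformly on compact subsets of $\{\theta\cdot x>0\}$.
\end{lemma}

\begin{proof}
Let $0<\alpha<\infty$. We use weights close to the critical exponent, in the manner of Patterson (1976). Put $\epsilon_n=\alpha/(2n)$ and $w_n(z)=\eu^{-\phi_n(|z|)}$, where $\phi_n(0)=0$ and
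\[
\phi_n'=\alpha-\epsilon_n\ \text{ on }[0,R_n],\qquad \phi_n'=\alpha+\epsilon_n\ \text{ on }(R_n,\infty).
\]
The integral $Z_n=\int Uw_n$ is finite, and it tends to infinity as $R_n\to\infty$. We choose $R_n$ so that $Z_n\ge n\big(1+\int_{|z|\le n}U\big)$. The probability measure $d\nu_n=Z_n^{-1}Uw_n\,dz$ then gives mass at most $1/n$ to $\{|z|\le n\}$. We have
\[
Z_n^{-1}(w_n*U)(y)=\int\eu^{\phi_n(|z|)-\phi_n(|z-y|)}\,d\nu_n(z).
\]
The exponent is bounded by $2\alpha|y|$, and it equals $\alpha y\cdot z/|z|+O(\epsilon_n|y|+|y|^2/|z|)$. So a subsequence converges locally uniformly to
\[
W(y)=\int\eu^{\alpha\omega\cdot y}\,d\nu(\omega),
\]
where $\nu$ is a probability measure on the unit sphere of $F$. Since $\|w_n\|_{L^1}/Z_n\to0$, Lemma~\ref{lem:calculus}(iv) gives $W\in\cC$. For $\theta\in\operatorname{supp}\nu$, we have $W(y+R\theta)/W(R\theta)\to\eu^{\alpha\theta\cdot y}$ as $R\to\infty$.

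Now let $\alpha=\infty$. Fix $n\ge2$, put $\epsilon=1/n$, and define
\[
S(R)=\max_{|y|\le R}\int_{B(y,\epsilon)}U .
\]
This function admits no exponential bound. So for every $K>1$ there is $R\ge2n^3$ with $S(R+\epsilon)>KS(R)$ and $S(R)\ge1$. Let $y_0$ attain $S(R+\epsilon)$, so that $R<|y_0|\le R+\epsilon$. Put $\theta_n=y_0/|y_0|$ and
\[
\Omega=\{z\in F:\ \theta_n\cdot z\ge0,\ |z|\le n\},\qquad W_n(y)=\frac1{K^{1/2}S(R)}\int_\Omega U(y_0+y-z)\,dz .
\]
If $\theta_n\cdot y\ge\epsilon$ and $|y|\le n-1$, the set $y_0+y-\Omega$ contains $B(y_0,\epsilon)$. Hence $W_n(y)\ge K^{1/2}$.

If $\theta_n\cdot y\le-2\epsilon$ and $|y|\le n$, every point $z$ of $y_0+y-\Omega$ satisfies
\[
|z|^2\le|y_0|^2-4\epsilon|y_0|+4n^2\le(|y_0|-\epsilon)^2\le R^2 .
\]
This set is covered by $C_n$ balls of radius $\epsilon$ centred in it, where $C_n\ge1$ depends only on $n$ and $m$. Hence $W_n(y)\le C_nK^{-1/2}$.

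We choose $K^{1/2}\ge\max(nC_n,|\Omega|)$. Then $W_n$ is $\tau_n$ times an average of translates of $U$, with $\tau_n\le1$. Thus $P_n=(1-\tau_n)U+W_n\in\cP$. Along a subsequence $\theta_n\to\theta$. Then $W_n\to0$ locally uniformly on $\{\theta\cdot y<0\}$, and $W_n\to\infty$ locally uniformly on $\{\theta\cdot y>0\}$. Finally, we replace $P_n$ by $P_n(\cdot-\delta_n\theta)$, where $\delta_n\downarrow0$ slowly enough. This extends the bound to the closed half-space.
\end{proof}

We rotate the coordinates so that $\theta=e_1$, and write $x=(x_1,x')$. Let $\Pi$ be the reflection $x_1\mapsto-x_1$. In both cases we will show that
\begin{equation}\label{eqn:mirror}
\eu^{\iu aX(x_1)}\Pi\in\cG\qquad\text{for all }a\in\R .
\end{equation}
The case $a=0$ gives $\Pi\in\cG$, so \eqref{eqn:mirror} implies Lemma~\ref{lem:steep}. It suffices to test on finite families of products $b(-x_1)\varphi(x')$, with $b$ and $\varphi$ smooth and compactly supported. Below, $\sigma=\sigma(t)=L-vt$ runs from $L$ to $-L$. The total time is $2L/v$, and the speed $v$ tends to infinity.

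\subsection*{A.2\ Reflection by the exponential wall}

After rescaling $x$ and $t$, we may assume that $\alpha=2$. Then $X(r)=-\log\cosh r$. Let $L$ be a large integer and $v=\eu^L$. We define
\[
J_\sigma[b](x_1)=\Big(\frac v{2\pi}\Big)^{1/2}\int_\R\exp\big(\iu(\eu^{x_1}\sinh r-vr)\big)\,b(r-\sigma)\,dr .
\]
The kernel comes from a classical integral representation of the Macdonald functions (Watson, 1944, Chapter VI). We only need the identity
\[
(-\partial_{x_1}^2+\eu^{2x_1})\exp(\iu\eu^{x_1}\sinh r)=-\partial_r^2\exp(\iu\eu^{x_1}\sinh r).
\]
Integrating by parts in $r$, we obtain
\begin{equation}\label{eqn:exact}
\Big(\iu\partial_t+\frac12\partial_{x_1}^2-\frac12\eu^{2x_1}\Big)\big(\eu^{-\iu v^2t/2}J_{\sigma}[b]\big)=\frac12\eu^{-\iu v^2t/2}J_{\sigma}[b''].
\end{equation}
We pass to the frame centred at the classical trajectory $q(\sigma)=\log(v/\cosh\sigma)$. With $z=x_1-q(\sigma)$,
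\begin{equation}\label{eqn:frame}
\begin{gathered}
J_\sigma[b]=\eu^{-\iu v\sigma}\Big(\frac v{2\pi}\Big)^{1/2}\int\eu^{\iu v\Theta_\sigma(z,r)}b(r)\,dr,\\
\Theta_\sigma(z,r)=\eu^z(\sinh r+\tanh\sigma\cosh r)-r .
\end{gathered}
\end{equation}
Let $\operatorname{supp}b\subset[-K,K]$. We have
\[
\partial_r\Theta_\sigma=\eu^z(\cosh r+\tanh\sigma\sinh r)-1,
\]
and the bracket lies between $\eu^{-|r|}$ and $\eu^{|r|}$. So the phase is non-stationary for $K+1\le|z|\le K+2$. In this region $J_\sigma[b]$ and its $z$-derivative are $O(v^{-N})$ for every $N$, uniformly in $\sigma$. Everywhere, $|J_\sigma[b]|\le Cv^{1/2}$.

Let $\chi$ be smooth, equal to $1$ on $[-K-1,K+1]$ and supported in $[-K-2,K+2]$. Put
\[
\Psi_b(t,x)=\eu^{-\iu v^2t/2}\,\chi(x_1-q(\sigma))\,J_{\sigma}[b](x_1)\,\varphi(x').
\]
While $\sigma\in[j,j+1]$, $j\in\mathbb Z$, we use the potential
\[
U_j=U(x-q(j)e_1)+\tfrac12\eu^{2x_1}\in\cP .
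\]
Since $|q'|\le1$, its first term is bounded on the support of $\Psi_b$, uniformly in $j$ and $v$. By \eqref{eqn:exact} and the above bounds,
\[
\|(\iu\partial_t-H_{U_j})\Psi_b\|\le Cv^{1/2}.
\]
By Duhamel's formula, the exact evolution follows $\Psi_b$ on each half of the time interval, with an error $O(v^{-1/2}\log v)$.

We now examine three instants. At $\sigma=\pm L$, we have $\tanh\sigma=\pm1+O(v^{-2})$. We can therefore replace the phase in \eqref{eqn:frame} by $\pm\eu^{z\pm r}-r$, with an error $O(v^{-1/2})$. This phase has the single non-degenerate critical point $r=\mp z$. Stationary phase gives
\[
J_{\pm L}[b]=\eu^{\mp\iu vL\pm\iu\pi/4}\,\eu^{\pm\iu v(1+z)}\,b(\mp z)+o(1),
\]
uniformly for $|z|\le K+2$. Up to $o(1)$ and to Weyl operators that do not depend on $b$ and $\varphi$, the initial value of $\Psi_b$ is thus $b(-x_1)\varphi(x')$, and its final value is $b(x_1)\varphi(x')$.

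At $\sigma=0$, we have $z=x_1-L$ and $\partial_r\Theta_0=\eu^{z-X(r)}-1$. Hence $\eu^{\iu az}-\eu^{\iu aX(r)}$ is a smooth multiple of $\partial_r\Theta_0$. One integration by parts in \eqref{eqn:frame} shows that, at this instant,
\[
\|\eu^{\iu a(x_1-L)}\Psi_b-\Psi_{\eu^{\iu aX}b}\|=O(v^{-1/2}).
\]
We apply the Weyl operator $\eu^{\iu a(x_1-L)}$ at $\sigma=0$, and the appropriate Weyl operators at the two ends. The result is an element of $\cR_{2L/v}$, independent of $b$ and $\varphi$, that maps $b(-x_1)\varphi$ to $\eu^{\iu aX(x_1)}b(x_1)\varphi+o(1)$. This proves \eqref{eqn:mirror}.

\subsection*{A.3\ Reflection by the hard wall}

Here $X(r)=-|r|$. By density, we may assume that the finitely many functions $b$ are supported in $(-L,L)\setminus\{0\}$, with $L$ fixed. Then $\eu^{\iu aX}b$ is smooth as well. Following the method of images, we put
\[
\Psi_b(t,x)=\eu^{-\iu v^2t/2}\big[\eu^{-\iu vx_1}b(x_1-\sigma)-\eu^{\iu vx_1}b(-x_1-\sigma)\big]\varphi(x')\qquad(x_1\le0),
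\]
and $\Psi_b=0$ for $x_1>0$. This function vanishes on $\{x_1=0\}$, so it lies in $H^1(\R^d)$. Its support is contained in a fixed compact set. In the open half-space $\{x_1<0\}$, the residual $(\iu\partial_t-H_{P_n})\Psi_b$ is bounded in $L^2$, uniformly in $n$, $v$ and $t$. By the Riemann--Lebesgue lemma, $\|\Psi_b(t)\|=\|b\|\|\varphi\|+o(1)$ as $v\to\infty$.

Let $[t_0,t_1]$ be one half of the time interval, and let $\psi_n(t)=\eu^{-\iu(t-t_0)H_{P_n}}\Psi_b(t_0)$. For fixed $v$, conservation of energy bounds
\[
\|\nabla\psi_n\|^2+\int P_n|\psi_n|^2
\]
uniformly in $n$ and $t$. Hence $\psi_n\to0$ in $L^2_{\rm loc}(\{x_1>0\})$, uniformly in $t$. Together with the $H^1$ bound, this shows that the traces of $\psi_n$ on $\{x_1=0\}$ tend to zero in $L^2_{\rm loc}$, uniformly in $t$. Integration by parts in the half-space gives
\[
\Big|\frac d{dt}\langle\psi_n,\Psi_b\rangle\Big|\le C+\frac12\int_{\{x_1=0\}}|\psi_n|\,|\partial_{x_1}\Psi_b(t,0^-,x')|\,dx',
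\]
with $C$ independent of $n$ and $v$. Since $t_1-t_0=L/v$, we conclude that
\[
\lim_{v\to\infty}\limsup_{n\to\infty}\|\psi_n(t_1)-\Psi_b(t_1)\|=0 .
\]
At $\sigma=L$, the function $\Psi_b$ is a Weyl operator applied to $b(-x_1)\varphi$. At $\sigma=-L$, it is a Weyl operator applied to $b(x_1)\varphi$. At $\sigma=0$, we have exactly $\eu^{\iu ax_1}\Psi_b=\Psi_{\eu^{\iu aX}b}$. Composing these steps as in A.2 proves \eqref{eqn:mirror} and completes the proof of Lemma~\ref{lem:steep}. \qed

\end{document}
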